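\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,booktabs}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\spr}{\operatorname{sp}}

\title{Countable equivalence relations below the sequence spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Wang proved that the universal countable Borel equivalence relation does not
reduce to any of the coset relations $\ell_p$, $1\le p<\infty$. We study the
countable relations that do. We disprove Hjorth's conjecture that every
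countable Borel equivalence relation below $\ell_1$ is hyperfinite. We then
show that, whenever $1\le p<q<\infty$ and $q>2$, some countable Borel
equivalence relation reduces to $\ell_q$ but not to $\ell_p$, even after a
null set is discarded. Modulo null sets this range is optimal, and we list all
the sets of exponents that can occur. The construction also gives subsets of
$\ell_q$ of bounded geometry that do not coarsely embed into $\ell_p$ for
$2\le p<q$, and a nonamenable contracting self-similar group.
\end{abstract}

\section{Introduction}
\subsection{The problem and its history}
For $1\le p<\infty$, the symbol $\ell_p$ stands both for the Banach space and
for the relation $x-y\in\ell_p$ on $\R^\N$. The same convention applies to
$c_0$. Dougherty and Hjorth \cite{DH} showed that $\ell_p\le_B\ell_q$ if and
only if $p\le q$. Hjorth \cite{Hjorth} showed that a Borel equivalence relation
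below $\ell_1$ is either essentially countable or bireducible with $\ell_1$.
His dichotomy leaves open which countable relations occur. The conjecture
attributed to him is that only the hyperfinite ones do, so that nothing lies
strictly between $E_0$ and $\ell_1$; see \cite{Kanovei} for the problem and
\cite[Section~5.3]{Wang} for the attribution.

The earlier results exclude particular relations. Thomas
\cite[Theorem~6.12]{Thomas} proved $E_\infty\nleq_B\ell_2$ for the universal
countable relation $E_\infty$. Wang \cite[Theorems~1.1 and~1.2]{Wang} proved
that $E_\infty\le_B c_0$, and that neither $E_\infty$ nor the universal
treeable relation $E_{\infty T}$ reduces to $\ell_p$ for any finite $p$.
Wang's obstruction is spectral gap, which excludes all exponents at once. It
therefore does not show whether the class of countable relations below
$\ell_p$ depends on $p$, and \cite{Wang} leaves Hjorth's conjecture open.

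\subsection{Statements and the questions behind them}
Let $E$ be a countable Borel equivalence relation on $X$ and $\mu$ a Borel
probability on $X$. Define the \emph{exponent sets}
\begin{align*}
 S(E)&=\{q\in[1,\infty):E\le_B\ell_q\},\\
 S(E,\mu)&=\{q\in[1,\infty):E|X'\le_B\ell_q
       \text{ for some conull Borel }X'\subseteq X\}.
\end{align*}
In this notation Wang's nonreductions read
$S(E_\infty)=S(E_{\infty T})=\varnothing$.

\begin{theorem}[Failure of Hjorth's conjecture]\label{main:hjorth}
There is a treeable countable Borel equivalence relation $T$ with
\[
 E_0<_B T<_B\ell_1.
\]
It is the orbit relation of a free probability-preserving action of the free
group $\mathbb F_2$, and one continuous map reduces it to every $\ell_q$ and
to $c_0$.
\end{theorem}
The proof uses the iterated $\Z/2$-homology covers and their walls, which
Arzhantseva, Guentner and \v Spakula \cite{AGS} used to embed a box space of
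$\mathbb F_2$ coarsely into Hilbert space. The new point is that the same
walls, suitably weighted, recognize the orbits in the profinite limit.

\begin{theorem}[Countable relations detect the exponent]\label{main:hierarchy}
Let $I$ be one of the sets
\[
 (r,\infty)\quad(2\le r<\infty),\qquad
 [r,\infty)\quad(2<r<\infty),\qquad \varnothing.
\]
There are a countable Borel equivalence relation $E$ and a probability $\mu$
with $S(E)=S(E,\mu)=I$. In particular, if $1\le p<q<\infty$ and $q>2$, some
countable Borel equivalence relation reduces to $\ell_q$ and not to $\ell_p$.
\end{theorem}
Every countable Borel relation reduces to $E_\infty$, so this contains Wang's
theorem $E_\infty\nleq_B\ell_p$. For $p\ge2$ it finds the obstruction already
below all the relations $\ell_q$ with $q>p$. It also shows that, for $q>2$,
the Dougherty--Hjorth nonreduction $\ell_q\nleq_B\ell_p$ is witnessed by a
countable relation.

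\begin{theorem}[The complete list]\label{main:list}
The sets $S(E,\mu)$ are exactly $[1,\infty)$ and the sets in
Theorem~\ref{main:hierarchy}. Thus, for $1\le p<q<\infty$, the same countable
relations reduce to $\ell_p$ and to $\ell_q$ modulo null sets if and only if
$q\le2$.
\end{theorem}

The inequality behind Theorem~\ref{main:hierarchy} has two consequences
outside descriptive set theory.

\begin{theorem}[Coarse embeddings and contracting groups]\label{main:other}
\leavevmode
\begin{enumerate}
\item[(a)] For $2\le p<q<\infty$, the Banach space $\ell_q$ has a subset of
bounded geometry that does not coarsely embed into $\ell_p$.
\item[(b)] There is a finitely generated contracting self-similar group that
is not amenable.
\end{enumerate}
\end{theorem}
For the whole space $\ell_q$, the nonembedding in (a) is due to Johnson and
Randrianarivony \cite{JR} when $p=2$ and to Mendel and Naor \cite{MN08} in
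general. Contracting groups have no nonabelian free subgroups \cite{Nek10},
and they are amenable when the limit space has conformal dimension less than
two \cite{MNZ}. We know of no earlier example for (a) or (b).

\subsection{Scope and the table of exponents}
Table~\ref{tab} gives a witness for each exponent set. The last three rows
refer to a construction with integer parameters $K_k$ and $n_k$. Its $k$th
step subdivides the edges of a graph into $K_k$ parts, takes an $n_k$-fold
product, and restores bounded degree with an expander.

\begin{table}[htbp]
\centering
\begin{tabular}{ll}
\toprule
Exponent set & Witness\\
\midrule
$[1,\infty)$ & the relation $T$\\
$(r,\infty)$, $r\ge2$ & $n_k=2\lceil(k+1)K_k^r\rceil$\\
$[r,\infty)$, $r>2$ & $n_k=2\lceil K_k^r/(k+1)\rceil$\\
$\varnothing$ & $n_k=2^{K_k}$\\
\bottomrule
\end{tabular}
\caption{The exponent sets. In the last three rows $K_k=2^{k+1}$.}
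\label{tab}
\end{table}

The degree reduction is the replacement product of Reingold, Vadhan and
Wigderson \cite{RVW}. The gain from the product is a form of metric cotype
\cite{MN08}, and iterating nonlinear inequalities along such products is an
idea of Mendel and Naor \cite{MN14}. Pairs consisting of a covering and a
contraction are standard in the theory of self-similar groups \cite{Nek05}.
The additional difficulty here is that the increments of a Borel reduction
need not be integrable, so every estimate has to hold for a truncated
distance.

One question is not settled. Theorems~\ref{main:hjorth}
and~\ref{main:hierarchy} give reductions defined everywhere, but our passage
from $\ell_2$ to $\ell_1$ in Theorem~\ref{main:list} discards a null set. We
do not know whether $2\in S(E)$ always implies $1\in S(E)$.

Section~\ref{sec:prelim} contains the preliminaries.
Section~\ref{sec:list} deduces Theorems~\ref{main:hierarchy}
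and~\ref{main:list} from the properties of the construction.
Section~\ref{sec:tree} proves Theorem~\ref{main:hjorth}.
Section~\ref{sec:construction} gives the construction,
Section~\ref{sec:obstruction} proves the nonreduction, and
Section~\ref{sec:other} proves Theorem~\ref{main:other}.

\section{Preliminaries}\label{sec:prelim}
\subsection{Borel reductions and countable relations}\label{sec:facts}
Our terminology is that of \cite{Gao,JKL}. Groups act on the right, and finite
sets carry their uniform probability. We use the following known facts.
\begin{enumerate}
\item Every countable Borel equivalence relation is the orbit relation of a
Borel action of a countable group (Feldman--Moore). It is hyperfinite if and
only if it reduces to $E_0$ (Dougherty--Jackson--Kechris). If it is not
smooth, then $E_0$ reduces to it (Harrington--Kechris--Louveau). See
\cite{Gao}.
\item The orbit relation of a free probability-preserving action of a
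nonamenable countable group is not hyperfinite \cite[Proposition~1.7]{JKL}.
That of a probability-preserving action of an amenable countable group is
hyperfinite on a conull Borel set \cite{OW}.
\item If $1\le p\le q<\infty$, then $E_0\le_B\ell_p\le_B\ell_q$ \cite{DH,Gao}.
The relation $\ell_1$ does not reduce to a countable Borel equivalence
relation \cite{Hjorth,Gao}.
\end{enumerate}

\subsection{Expanders and truncated distances}\label{sec:expanders}
Fix $2\le p<\infty$, and let $B$ be a finite-dimensional $\ell_p$-space with
the metric
\[
 \delta(u,v)=\min\{1,\|u-v\|\}.
\]
The notation $a\lesssim b$ means $a\le Cb$ with $C$ depending only on $p$.

On $Q=(\Z/N\Z)^2$, let $\sigma_1,\dots,\sigma_4$ be the permutations sending
$(a,b)$ to
\[
 (a+1,b),\quad(a,b+1),\quad(a+b,b),\quad(a,a+b).
\]
By Margulis's theorem \cite{Margulis,GG}, there is an absolute $c>0$ such that
$\sum_i|A\sigma_i\mathbin\triangle A|\ge c|A|$ whenever $|A|\le|Q|/2$. The next
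lemma combines Matou\v sek's extrapolation \cite{Matousek} with Wang's radial
truncation \cite[Section~5.2]{Wang}.

\begin{lemma}\label{lem:expander}
If $o\in B$ is a coordinatewise median of $H:Q\to B$, then
\[
 \E_\omega\,\delta(H(\omega),o)^p\lesssim
 \sum_{i=1}^4\E_\omega\,\delta(H(\omega\sigma_i),H(\omega))^p .
\]
\end{lemma}
\begin{proof}
Let $u:Q\to\R$ have median zero. Integrating over level sets gives
$c\,\E|u|\le\sum_i\E|u(\omega\sigma_i)-u(\omega)|$. Apply this to
$|u|^{p-1}u$. The bound
$\bigl||a|^{p-1}a-|b|^{p-1}b\bigr|\le p(|a|^{p-1}+|b|^{p-1})|a-b|$ and
H\"older's inequality then give
\[
 \E|u|^p\lesssim\sum_i\E|u(\omega\sigma_i)-u(\omega)|^p .
\]
The retraction $r(v)=v/\max\{1,\|v\|\}$ preserves the signs of the
coordinates, so every coordinate of $r(H-o)$ has median zero. Sum the last
inequality over these coordinates, and use $\|r(v)\|=\delta(v,0)$ and
$\|r(v)-r(v')\|\le2\delta(v,v')$.
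\end{proof}

\subsection{Conditioning on one coordinate}
Put $\Omega=\{0,1,\dots,5\}$.

\begin{lemma}\label{lem:bessel}
For $H:\Omega^n\to B$ and $a\in\Omega$,
\[
 \sum_{j=1}^n\bigl\|\E[H\mid\omega_j=a]-\E H\bigr\|^p\lesssim\E\|H\|^p .
\]
\end{lemma}
\begin{proof}
Summing over coordinates, we may assume that $H$ is scalar. The $j$th
difference is the inner product of $H$ with $6\cdot1_{\{\omega_j=a\}}-1$.
These functions are orthogonal and have squared norm $5$. Hence the linear
map from $H$ to the sequence of differences has norm at most $\sqrt5$ from
$L^2$ to $\ell_2^n$. It has norm at most $2$ from $L^\infty$ to
$\ell_\infty^n$. Apply the Riesz--Thorin theorem.
\end{proof}

\section{The list of exponents and its inputs}\label{sec:list}
\subsection{Exponents at most two}
\begin{proposition}\label{prop:collapse}
If $2\in S(E,\mu)$, then $1\in S(E,\mu)$.
\end{proposition}
\begin{proof}
After discarding a null set, let $f$ reduce $E$ to $\ell_2$, and let $E$ be
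induced by a countable group $\{\gamma_i:i\in\N\}$. Choose $0=N_0<N_1<\cdots$
such that, for each $k\ge1$, the inequalities
\[
 \sum_{n\ge N_k}|f_n(x\gamma_i)-f_n(x)|^2\le4^{-k}\qquad(i\le k)
\]
hold outside a set of measure at most $2^{-k}$. By Borel--Cantelli, every $x$
in some conull Borel set $X'$ satisfies them for all large $k$. Let $f^k$ be
the block of coordinates in $[N_k,N_{k+1})$. For $x,y\in X'$,
\[
 x\mathrel Ey\ \Longrightarrow\ \sum_k\|f^k(x)-f^k(y)\|_2<\infty
 \ \Longrightarrow\ f(x)-f(y)\in\ell_2\ \Longrightarrow\ x\mathrel Ey .
\]
By Khintchine's inequality, every finite-dimensional Euclidean space has a
linear map $U$ into a finite-dimensional $\ell_1$-space with
$\|v\|_2/2\le\|Uv\|_1\le\|v\|_2$. Applying such a map to each block gives a
reduction of $E|X'$ to $\ell_1$.
\end{proof}

\subsection{Completing the list}
Sections~\ref{sec:construction} and~\ref{sec:obstruction} prove the following
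statement.

\begin{theorem}\label{thm:family}
There are constants $\Lambda_p$, $2\le p<\infty$, with the following property.
For all sequences of integers $K_k\ge2$ and even integers $n_k\ge2$, there are
a countable Borel equivalence relation $E$ and a probability $\mu$ such that:
\begin{enumerate}
\item[(a)] if $1\le q<\infty$ and $\sum_k\prod_{l<k}n_lK_l^{-q}<\infty$, then
$q\in S(E)$;
\item[(b)] if $2\le p<\infty$ and $n_k\ge\Lambda_pK_k^p$ for all large $k$,
then $p\notin S(E,\mu)$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorems~\ref{main:hierarchy} and~\ref{main:list}]
We always have $S(E)\subseteq S(E,\mu)$, and both sets are closed upwards by
the Dougherty--Hjorth theorem. Given $I$, take the parameters in
Table~\ref{tab}. Then $n_k/K_k^q\to0$ for $q\in I$, and $n_k/K_k^p\to\infty$
for $p\in[2,\infty)\setminus I$. Since $2\notin I$, Theorem~\ref{thm:family}
gives $S(E)=S(E,\mu)=I$.

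An upward closed subset of $[1,\infty)$ that omits $2$ is one of these sets
$I$. If $S(E,\mu)$ contains $2$, then it is $[1,\infty)$ by
Proposition~\ref{prop:collapse}. This last set occurs for $E_0$, and also
for $T$.
\end{proof}

\section{A treeable relation below \texorpdfstring{$\ell_1$}{l1}}
\label{sec:tree}
Let $N_0=\mathbb F_2$, and let $N_{k+1}$ be generated by the squares of the
elements of $N_k$. These are normal subgroups of finite index. Let $G_k$ be
the Cayley multigraph of $\mathbb F_2/N_k$, with one edge from $u$ to $us$ for
each vertex $u$ and each of the two free generators $s$.

For $\gamma\in\mathbb F_2$, let $w_k(\gamma)$ be the set of edges of $G_k$
traversed an odd number of times by the path that starts at the identity and
spells $\gamma$. If $\eta\in N_k$, then
$w_k(\eta\gamma)=w_k(\eta)\mathbin\triangle w_k(\gamma)$. Hence $w_k$ is empty
on $N_{k+1}$, and $w_k(\gamma)$ depends only on $\gamma$ modulo $N_{k+1}$.

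\begin{lemma}\label{lem:girth}
Every nonidentity element of $N_k$, and hence every cycle of $G_k$, has length
at least $2^k$.
\end{lemma}
\begin{proof}
A cycle of $G_k$ spells a nonempty reduced word in $N_k$, so the second
assertion follows from the first. The case $k=0$ is clear. A nonempty reduced
word in $N_{k+1}$ traces a closed path without backtracking in $G_k$. The
edges of this path contain a cycle, and each is traversed an even number of
times. So the word has length at least $2\cdot2^k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:hjorth}]
By Lemma~\ref{lem:girth}, $\mathbb F_2$ is a subgroup of the compact group
$G=\varprojlim\mathbb F_2/N_k$. Its action by right translation is free and
preserves Haar measure. The orbit relation $T$ is therefore treeable and not
hyperfinite, so $E_0<_BT$.

For $x\in G$, let $x_k$ be its image in $\mathbb F_2/N_k$, and define $w_k(x)$
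from $x_{k+1}$. Let $f(x)$ be the concatenation of the finite vectors
$2^{-k}1_{w_k(x)}$, $k\in\N$. This map is continuous. For $x,y\in G$, put
$c_k=w_k(x)\mathbin\triangle w_k(y)$. Then
\begin{equation}\label{eq:walls}
 \|f(x)-f(y)\|_1=\sum_k2^{-k}|c_k| .
\end{equation}
If $y=x\gamma$, then $|c_k|\le|\gamma|$ for all $k$, and the sum is finite.

Conversely, suppose only that $|c_k|<2^{k-2}$ for all large $k$. Then $c_k$
contains no cycle, and its boundary modulo $2$ is $x_k+y_k$. Every nontrivial
finite tree has at least two leaves. So either $c_k$ is empty and $x_k=y_k$,
or $c_k$ is a path from $x_k$ to $y_k$. In both cases there is
$\gamma_k\in\mathbb F_2$ with $|\gamma_k|<2^{k-2}$ and $y_k=x_k\gamma_k$. The
element $\gamma_k^{-1}\gamma_{k+1}$ lies in $N_k$ and has length less than
$2^k$, so it is the identity. Thus $\gamma_k$ is eventually a fixed $\gamma$,
and $y=x\gamma$. By \eqref{eq:walls}, $f$ reduces $T$ to $\ell_1$. The
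reduction is strict by Section~\ref{sec:facts}.

To get one map for all the targets, let $\mathcal U_k$ be the family of all
sets of edges of $G_k$. For $U\in\mathcal U_k$ put
\[
 f'_{k,U}(x)=\max\{0,\,1-2^{2-k}|w_k(x)\mathbin\triangle U|\}.
\]
If $y=x\gamma$, these coordinates differ by at most $2^{2-k}|\gamma|$. If
$|c_k|\ge2^{k-2}$, they differ by $1$ at $U=w_k(x)$. So $f'$ reduces $T$ to
$c_0$. For the simultaneous statement we need summable increments as well,
and we obtain them by using a different description of the same walls.
Send $x$ to the vector $F_k(x)=2^{-k/2}1_{w_k(x)}$ of a Euclidean space. Then
$\|F_k(x)-F_k(y)\|_2^2=2^{-k}|c_k|$. By the preceding paragraphs, these norms
are summable when $x\mathrel Ty$, and they do not tend to zero otherwise.
Thus the single continuous map $(F_k)_k$ reduces $T$ to the coset relation of
the $\ell_q$-sum of these Euclidean spaces for every $q$, and to that of
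their $c_0$-sum. This is the sense of the last assertion of the theorem. For
each target it yields a reduction to the scalar relation $\ell_q$ or $c_0$,
since every Euclidean space embeds linearly, with distortion at most $2$, in a
finite-dimensional $\ell_q$-space or $\ell_\infty$-space (Dvoretzky's
theorem).
\end{proof}

\section{The recursive construction}\label{sec:construction}
\subsection{Subdivision, product, and degree reduction}
Let $\Gamma$ be the free group on $s_1,\dots,s_5$. For a $\Gamma$-set $Z$, let
$\overline Z$ be the metric graph with vertex set $Z$ and one edge of length
one, labelled $i$, from $z$ to $zs_i$ for each $z$ and $i$. Its path distance
$d$ may take the value $\infty$. The \emph{initial vertex} of an interior
point of this edge is $z$, and a vertex is its own initial vertex. An
equivariant map $Z\to Z'$ induces a $1$-Lipschitz covering map
$\overline Z\to\overline{Z'}$.

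The graph $R$ of the one-point set $\{*\}$ is a rose with five petals. Write
$\rho:\overline Z\to R$ for the covering. A point $u\in\overline Z$ is
determined by its initial vertex and $\rho(u)$. In $R$, a path without
backtracking of length less than $1/2$ is a geodesic. Therefore
\begin{equation}\label{eq:local}
 d(u,u')<\tfrac12\quad\Longrightarrow\quad d(\rho(u),\rho(u'))=d(u,u').
\end{equation}

Divide every edge into $K\ge2$ equal parts, and let $Z[K]\subseteq\overline Z$
be the resulting vertex set. Using the initial vertex and $\rho$, identify
\[
 Z[K]=Z\times V,\qquad V=\{*\}[K],\qquad |V|\le5K .
\]
For $1\le i\le5$, let $t_i$ be the permutation of $Z[K]$ that moves every
point on an edge labelled $i$ forward by $1/K$ along the edges labelled $i$,
and fixes the interior points of the other edges. Thus $zt_i^K=zs_i$ for
$z\in Z$. Let $t_0$ be the identity.

Let $n\ge2$ be even. Identify $\Omega^n$ with $(\Z/6^{n/2}\Z)^2$ by any
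bijection, so that $\sigma_1,\dots,\sigma_4$ act on $\Omega^n$. For
$m\in Z[K]^n$ and $\omega\in\Omega^n$, put
$m\cdot\omega=(m_jt_{\omega_j})_{j\le n}$. Define a new $\Gamma$-set by
\begin{equation}\label{eq:Y}
 \begin{gathered}
 Y(Z)=Z[K]^n\times\Omega^n,\\
 (m,\omega)s_i=(m,\omega\sigma_i)\quad(i\le4),\qquad
 (m,\omega)s_5=(m\cdot\omega,\omega).
 \end{gathered}
\end{equation}
An equivariant map $Z\to Z'$ induces one from $Y(Z)$ to $Y(Z')$. We have
$(z,v)t_i=(z\gamma,vt_i)$, where $\gamma\in\{1,s_i\}$ depends only on $v$ and
$i$. So if $Z$ has an invariant probability, the product probabilities on
$Z[K]$ and $Y(Z)$ are invariant under the $t_i$ and the $s_i$, respectively.

For $j\le n$, define $\pi_j:\overline{Y(Z)}\to\overline Z$ as follows. It
sends the vertex $(m,\omega)$ to $m_j$. If $t_{\omega_j}$ moves $m_j$, it maps
the outgoing edge labelled $5$ linearly onto the segment of length $1/K$
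along which $m_j$ moves. It is constant on all other edges. Then:
\begin{enumerate}
\item[(P1)] $\pi_j$ is $1/K$-Lipschitz;
\item[(P2)] $\pi_j$ commutes with the maps induced by an equivariant map
$Z\to Z'$;
\item[(P3)] if $u$ has initial vertex $((z_l,v_l)_{l\le n},\omega)$, then
$\pi_j(u)$ has initial vertex $z_j$.
\end{enumerate}

\subsection{The limit space}
Fix sequences $K_k$ and $n_k$ as in Theorem~\ref{thm:family}. Let $Y_k$ be the
operation \eqref{eq:Y} with parameters $K_k,n_k$, and put
\[
 L_k=Y_k(\{*\}),\qquad
 X_k=\varprojlim_D\,Y_kY_{k+1}\cdots Y_{D}(\{*\}).
\]
Then $X_k=Y_k(X_{k+1})$ as a $\Gamma$-set. As a set this is
$L_k\times X_{k+1}^{n_k}$, and the projection to $L_k$ is equivariant.

A \emph{node of depth $k$} is a sequence $\xi=(j_0,\dots,j_{k-1})$ with
$1\le j_l\le n_l$; we write $|\xi|=k$. Unfolding the recursion gives
\[
 X:=X_0=\prod_\xi L_{|\xi|}.
\]
We call $x(\xi)$ the \emph{label} of $x$ at $\xi$. The product probability
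$\mu$ on $X$ is $\Gamma$-invariant, since $\Gamma$ permutes each finite set
in the inverse system. The same holds for every $X_k$.

For $\xi=(j_0,\dots,j_{k-1})$, let $\phi_\xi:X\to\overline{L_k}$ be the
composite
\[
 X\subseteq\overline{X_0}\xrightarrow{\ \pi_{j_0}\ }\overline{X_1}
 \longrightarrow\cdots\xrightarrow{\ \pi_{j_{k-1}}\ }\overline{X_k}
 \longrightarrow\overline{L_k},
\]
and put $d_k(x,y)=\max_{|\xi|=k}d(\phi_\xi(x),\phi_\xi(y))$.

\begin{lemma}\label{lem:geometry}
The point $\phi_\xi(x)$ depends only on the labels of depth at most $|\xi|$.
Moreover:
\begin{enumerate}
\item[(a)] $d_k(x,xs_i)\le(K_0\cdots K_{k-1})^{-1}$;
\item[(b)] if $k$ is the least depth at which $x$ and $y$ differ, then
$d_k(x,y)\ge1/2$;
\item[(c)] if $d_{k+1}(x,y)<1/2$, then $d_{k+1}(x,y)\le d_k(x,y)/K_k$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) follows from (P1). By (P3), the initial vertex of $\phi_\xi(x)$ is
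$x(\xi)$. Applying (P2) to $X_{k+1}\to\{*\}$, where $k=|\xi|$, gives
\begin{equation}\label{eq:compatible}
 \rho(\phi_{\xi j}(x))=\pi_j(\phi_\xi(x)),
\end{equation}
with $\pi_j:\overline{L_k}\to R$ on the right. Also
$\rho(\phi_\varnothing(x))=*$. By induction, $\rho(\phi_\xi(x))$ depends only
on the labels of depth less than $|\xi|$, which gives the first assertion.

In (b), choose $\xi$ of depth $k$ with $x(\xi)\ne y(\xi)$. Then $\phi_\xi(x)$
and $\phi_\xi(y)$ are distinct points with the same image in $R$, and
\eqref{eq:local} applies. Part (c) follows from \eqref{eq:local},
\eqref{eq:compatible} and (P1).
\end{proof}

\subsection{The relation and its reduction}
Define a Borel equivalence relation on $X$ by
\[
 x\mathrel Ey\quad\Longleftrightarrow\quad d_k(x,y)\longrightarrow0 .
\]
It contains the orbit relation of $\Gamma$ by Lemma~\ref{lem:geometry}(a). To
see that it is countable, fix $x$ and $k$, and consider the points $y$ with
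$d_l(x,y)<1/4$ for all $l\ge k$. By Lemma~\ref{lem:geometry}(b), any two of
them that are distinct differ at a depth less than $k$. So there are finitely
many of them, and each class is a countable union of finite sets.

\begin{proof}[Proof of Theorem~\ref{thm:family}(a)]
For $u\in\overline{L_k}$ define the finite vector
\[
 \kappa(u)=\bigl(\max\{0,\tfrac12-d(u,c)\}\bigr)_{c\in L_k[8]} .
\]
Each coordinate is $1$-Lipschitz. The graph has degree $10$, so at most $50$
coordinates of $\kappa(u)$ are nonzero. Every $u$ is within $1/16$ of some
$c\in L_k[8]$. Hence
\begin{equation}\label{eq:tent}
 \|\kappa(u)-\kappa(u')\|_1\le100\,d(u,u'),\qquad
 d(u,u')\ge\tfrac14\ \Longrightarrow\
 \|\kappa(u)-\kappa(u')\|_\infty\ge\tfrac18 .
\end{equation}
Let $f(x)$ be the concatenation of the vectors $\kappa(\phi_\xi(x))$ over all
nodes. This map is continuous.

If $x\mathrel Ey$, then Lemma~\ref{lem:geometry}(c) gives a constant $C$ with
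$d_k(x,y)\le C(K_0\cdots K_{k-1})^{-1}$ for all large $k$. There are
$n_0\cdots n_{k-1}$ nodes of depth $k$, so they contribute at most
$(100C)^q\prod_{l<k}n_lK_l^{-q}$ to $\|f(x)-f(y)\|_q^q$. This is summable.

Conversely, if $f(x)-f(y)\in\ell_q$, then \eqref{eq:tent} gives
$d_k(x,y)<1/4$ for all large $k$. Lemma~\ref{lem:geometry}(c) then gives
$d_k(x,y)\to0$.
\end{proof}

\section{The obstruction}\label{sec:obstruction}
Throughout this section $2\le p<\infty$, and $B$, $\delta$ and $\lesssim$ are
as in Section~\ref{sec:expanders}. In particular, implied constants do not
depend on $K$, $n$, or the dimension of $B$.

\subsection{Barycenters for the truncated distance}
An ordinary average can be moved arbitrarily far by a set of small measure.
We use an average that ignores outlying points. For a finitely supported
probability $\nu$ on $B$ and $u\in B$, put
\[
 \delta_\nu(u)=\int\delta(u,v)\,d\nu(v),\qquad
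 \spr(\nu)=\int\delta_\nu\,d\nu,\qquad
 w_\nu(u)=\max\{0,\tfrac14-\delta_\nu(u)\}.
\]
By the triangle inequality, $\spr(\nu)\le2\delta_\nu(o)$ for every $o\in B$,
and the set $U_\nu=\{w_\nu>0\}$ has norm diameter at most $1/2$. If
$\spr(\nu)\le1/8$, then $\int w_\nu\,d\nu\ge1/8$, and we define
\[
 b(\nu)=\frac{\int u\,w_\nu(u)\,d\nu(u)}{\int w_\nu\,d\nu}.
\]
This point is within $1/2$ of every point of $U_\nu$. For a threshold
$\tau\in[1/16,1/8]$, put $b_\tau(\nu)=b(\nu)$ if $\spr(\nu)\le\tau$, and
$b_\tau(\nu)=0$ otherwise.

We keep the jumps of $b_\tau$ separate from its continuous variation. Let
$J_\tau(\nu,\nu')$ be $1$ if exactly one of $\spr(\nu),\spr(\nu')$ is at most
$\tau$, and $0$ otherwise. Let $\beta(\nu,\nu')=\delta(b(\nu),b(\nu'))$ if
both points are defined, and $0$ otherwise. Then
\begin{equation}\label{eq:split}
 \delta(b_\tau(\nu),b_\tau(\nu'))\le\beta(\nu,\nu')+J_\tau(\nu,\nu').
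\end{equation}
We write $\E_\tau$ for the uniform average over $[1/16,1/8]$.

\begin{lemma}\label{lem:barycenter}
Let $H:\Omega^n\to B$, $o\in B$, $a\in\Omega$, and
$\varepsilon=\E\,\delta(H,o)^p$. Let $\nu$ be the law of $H$, and $\nu_j$ its
law conditional on $\omega_j=a$. Then:
\begin{enumerate}
\item[(a)] $\delta(b_\tau(\nu),o)^p\lesssim\varepsilon$ for every $\tau$;
\item[(b)] $\sum_j\beta(\nu,\nu_j)^p\lesssim\varepsilon$;
\item[(c)] $\sum_j\E_\tau J_\tau(\nu,\nu_j)\lesssim\sqrt n\,\varepsilon$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) We have $\delta_\nu(o)\le\varepsilon^{1/p}$. If $\delta_\nu(o)\ge1/32$,
the claim follows from $\delta\le1$. Otherwise $\spr(\nu)<1/16$ and
$o\in U_\nu$. Then $\|u-o\|=\delta(u,o)$ on $U_\nu$, so
\[
 \|b_\tau(\nu)-o\|\le8\int\delta(u,o)w_\nu(u)\,d\nu(u)\le2\delta_\nu(o).
\]

For the other parts, note that $\nu_j\le6\nu$, and put
\[
 \Delta_j(u)=\delta_{\nu_j}(u)-\delta_\nu(u),\qquad
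 \alpha_j=\int|\Delta_j|\,d\nu .
\]
For fixed $u$, the scalar function $\delta(u,H)-\delta(u,o)$ is bounded in
absolute value by $\delta(H,o)\le1$. Lemma~\ref{lem:bessel}, with exponents
$p$ and $2$, gives $\sum_j|\Delta_j(u)|^p\lesssim\varepsilon$ and
$\sum_j|\Delta_j(u)|^2\lesssim1$. By the Jensen and Cauchy--Schwarz
inequalities,
\begin{equation}\label{eq:alpha}
 \sum_j\alpha_j^p\lesssim\varepsilon,\qquad\sum_j\alpha_j\lesssim\sqrt n .
\end{equation}

(b) We may assume that $b=b(\nu)$ is defined, and we need only consider those
$j$ for which $b(\nu_j)$ is defined. Write $w=w_\nu$ and $w_j=w_{\nu_j}$, so
that $|w_j-w|\le|\Delta_j|$. If $U_\nu$ and $U_{\nu_j}$ are disjoint, then
$\alpha_j\ge\int w\,d\nu\ge1/8$, and $\beta(\nu,\nu_j)\le8\alpha_j$.
Otherwise both sets lie within distance $1$ of $b$. Since
$\int(u-b)w\,d\nu=0$,
\[
 \Bigl(\int w_j\,d\nu_j\Bigr)\bigl(b(\nu_j)-b\bigr)
 =\int(u-b)w\,d(\nu_j-\nu)+\int(u-b)(w_j-w)\,d\nu_j .
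\]
The last integral has norm at most $6\alpha_j$. Put $F=(H-b)\,w(H)$. In both
cases we obtain
\[
 \beta(\nu,\nu_j)\le8\bigl\|\E[F\mid\omega_j=a]-\E F\bigr\|+48\alpha_j .
\]
Now $\|F\|\le\delta(H,b)\le\delta(H,o)+\delta(o,b)$, so (a) with $\tau=1/8$
gives $\E\|F\|^p\lesssim\varepsilon$. Lemma~\ref{lem:bessel} and
\eqref{eq:alpha} prove (b).

(c) If $\varepsilon\le192^{-p}$, then $\delta_\nu(o)$ and $\delta_{\nu_j}(o)$
are at most $1/32$. Hence $\spr(\nu),\spr(\nu_j)\le1/16$, and every
$J_\tau(\nu,\nu_j)$ vanishes. If $\varepsilon>192^{-p}$, it suffices to bound
the sum by a constant times $\sqrt n$. By the symmetry of $\delta$,
\[
 |\spr(\nu_j)-\spr(\nu)|=\Bigl|\int\Delta_j\,d(\nu_j+\nu)\Bigr|\le7\alpha_j .
\]
So $\E_\tau J_\tau(\nu,\nu_j)\le112\alpha_j$, and \eqref{eq:alpha} applies.
\end{proof}

\subsection{One smoothing step}
Let $\Gamma$ act by probability-preserving Borel maps on a standard
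probability space $Z$, and let $Y(Z)=(Z\times V)^n\times\Omega^n$ be as in
\eqref{eq:Y}. Let $s_i^{(j)}$ act by $s_i$ on the $j$th $Z$-coordinate and fix
all other coordinates. For a Borel map $g:Y(Z)\to B$, define
\[
 a_0(g)^p=\sum_{i=1}^5\E_y\,\delta(g(ys_i),g(y))^p,\qquad
 a_1(g)^p=\frac1n\sum_{j=1}^n\sum_{i=1}^5
        \E_y\,\delta(g(ys_i^{(j)}),g(y))^p .
\]

\begin{lemma}\label{lem:step}
For every such $g$ there is a Borel map $g':Y(Z)\to B$ with
\[
 \E\,\delta(g,g')^p\lesssim a_0(g)^p,\qquad
 a_1(g')^p\lesssim\Bigl(\frac{K^p}{n}+\frac K{\sqrt n}\Bigr)a_0(g)^p .
\]
\end{lemma}
\begin{proof}
For $m\in Z[K]^n$, let $h(m)$ be the coordinatewise least median of
$g(m,\cdot)$. Lemma~\ref{lem:expander} gives
\begin{equation}\label{eq:median}
 \E_{m,\omega}\,\delta(g(m,\omega),h(m))^p\lesssim a_0(g)^p .
\end{equation}
Put $\varepsilon(m)=\E_\omega\,\delta(h(m\cdot\omega),h(m))^p$. Pass from
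$h(m)$ to $h(m\cdot\omega)$ through $g(m,\omega)$ and
$g(m\cdot\omega,\omega)$. Since $s_5$ preserves the measure,
\eqref{eq:median} gives $\E_m\,\varepsilon(m)\lesssim a_0(g)^p$.

Let $\nu_m$ be the law of $\omega\mapsto h(m\cdot\omega)$, and $\nu_{m,j,a}$
its law conditional on $\omega_j=a$. Define $g_\tau(m)=b_\tau(\nu_m)$, and
regard it as a function on $Y(Z)$ that ignores $\omega$. It is jointly Borel
in $\tau$ and $m$. By \eqref{eq:median} and Lemma~\ref{lem:barycenter}(a) with
$o=h(m)$, every $g_\tau$ satisfies the first required inequality.

Next consider a single short move. Let $1\le i\le5$, and let $m'$ be obtained
by applying $t_i$ to the $j$th coordinate of $m$. Then
$\nu_{m,j,i}=\nu_{m',j,0}$. Using \eqref{eq:split} twice, we get
\[
 \delta(g_\tau(m),g_\tau(m'))\le\beta_{j,i}(m)+J_{j,i,\tau}(m),
\]
where
\begin{align*}
 \beta_{j,i}(m)&=\beta(\nu_m,\nu_{m,j,i})+\beta(\nu_{m'},\nu_{m',j,0}),\\
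 J_{j,i,\tau}(m)&=J_\tau(\nu_m,\nu_{m,j,i})+J_\tau(\nu_{m'},\nu_{m',j,0}).
\end{align*}
For each $j$, the map $m\mapsto m'$ preserves the measure. Hence
Lemma~\ref{lem:barycenter}(b) and (c) give
\begin{equation}\label{eq:short}
 \sum_j\E_m\,\beta_{j,i}^p\lesssim a_0(g)^p,\qquad
 \sum_j\E_\tau\E_m\,J_{j,i,\tau}\lesssim\sqrt n\,a_0(g)^p .
\end{equation}

Finally, we write $s_i^{(j)}$ as a chain of short moves in the $j$th
coordinate. Every $v\in V$ has the form $*\,t_l^u$ with $1\le l\le5$ and
$0\le u<K$, and then
\[
 (z,v)\,t_l^{-u}\,t_i^K\,t_l^u=(zs_i,v).
\]
The chain has at most $3K$ steps. The jump terms are integers and
$\delta\le1$. So H\"older's inequality is needed only when they all vanish,
and
\begin{equation}\label{eq:chain}
 \delta(g_\tau(ms_i^{(j)}),g_\tau(m))^p
 \le(3K)^{p-1}\sum_{\text{steps}}\beta^p+\sum_{\text{steps}}J .
\end{equation}
Here each step is read in its forward direction. It then applies some
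$t_{i'}$ at a point whose $j$th coordinate is $(z\gamma,v')$, where $i'$, $v'$
and $\gamma\in\{1,s_i\}$ do not depend on $z$, and its terms are
$\beta_{j,i'}$ and $J_{j,i',\tau}$ at that point. Each pair $(v',i')$ occurs at
most three times in the chain. Thus, for nonnegative functions $\psi_{i'}$ on
$Z[K]^n$ and each fixed $v$, the expected sum of these functions along the
chain is at most
\[
 3\sum_{i'}\sum_{v'\in V}\E[\psi_{i'}\mid v_j=v']
 =3|V|\sum_{i'}\E\psi_{i'}\le15K\sum_{i'}\E\psi_{i'} .
\]
Apply this to both sums in \eqref{eq:chain}, average over $j$, and use
\eqref{eq:short}. The result is
\[
 \E_\tau\,a_1(g_\tau)^p\lesssim
 \Bigl(\frac{K^p}n+\frac K{\sqrt n}\Bigr)a_0(g)^p .
\]
Take $g'=g_\tau$ for a $\tau$ at which $a_1(g_\tau)^p$ is at most its mean.
\end{proof}

Since $p\ge2$, we have $K/\sqrt n\le(K^p/n)^{1/2}$. We may therefore fix
$\Lambda_p$ so large that Lemma~\ref{lem:step} gives $a_1(g')\le a_0(g)/2$
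whenever $n\ge\Lambda_pK^p$.

\subsection{A Poincar\'e inequality at every depth}
The labels at a node $\xi$ and at its descendants form a copy of $X_{|\xi|}$.
Let $s_i^\xi$ act by $s_i$ on this copy and fix all other labels. It preserves
$\mu$. Extend $\delta$ to $\R^\N$, with value $1$ on pairs whose difference is
not in $\ell_p$. For a Borel map $g$ on $X$, put
\[
 a_k(g)^p=\frac1{n_0\cdots n_{k-1}}\sum_{|\xi|=k}\ \sum_{i=1}^5
          \E_x\,\delta(g(xs_i^\xi),g(x))^p .
\]
For $k=0,1$ this agrees with the earlier notation. We define $a_k$ in the
same way for maps on any $X_l$.

\begin{theorem}\label{thm:poincare}
Suppose $n_k\ge\Lambda_pK_k^p$ for all large $k$. There is $A<\infty$ such
that
\[
 a_k(g)\le A\,a_0(g)
\]
for every $k$ and every Borel map $g:X\to\R^\N$.
\end{theorem}
\begin{proof}
By monotone convergence it suffices to treat maps into finite-dimensional
spaces $B$. Let $A_{l,k}$ be the best constant in $a_k\le A_{l,k}a_0$ for all
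such maps on $X_l$. Thus $A_{l,0}=1$.

Given $g$ on $X_l=Y_l(X_{l+1})$, take $g'$ from Lemma~\ref{lem:step}. Then
$a_1(g')\le\theta_l\,a_0(g)$, where $\theta_l<\infty$ depends only on
$p,K_l,n_l$, and $\theta_l\le1/2$ for large $l$. Regard $g'$ as a function of
its $j$th $X_{l+1}$-coordinate, with the other coordinates fixed. Apply the
definition of $A_{l+1,k}$, integrate the $p$th powers, and average over $j$.
This gives $a_{k+1}(g')\le A_{l+1,k}\,a_1(g')$.

By Minkowski's inequality and the invariance of the measure,
\[
 a_{k+1}(g)\le a_{k+1}(g')+2\bigl(5\,\E\,\delta(g,g')^p\bigr)^{1/p}.
\]
Hence $A_{l,k+1}\le C+\theta_lA_{l+1,k}$, with $C\ge1$ depending only on $p$.
By induction, $A_{0,k}\le C\sum_{i\ge0}\prod_{l<i}\theta_l<\infty$.
\end{proof}

\subsection{Homomorphisms to \texorpdfstring{$\ell_p$}{lp}}
\begin{theorem}\label{thm:homomorphism}
Suppose $n_k\ge\Lambda_pK_k^p$ for all large $k$. Let $g:X\to\R^\N$ be Borel,
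with $g(xs_i)-g(x)\in\ell_p$ for all $i$ and almost every $x$. Then every
conull Borel set $X'$ contains uncountably many points whose images lie in a
single coset of $\ell_p$.
\end{theorem}
\begin{proof}
Let $g^{<N}$ and $g^{\ge N}$ consist of the first $N$ coordinates of $g$ and
of the remaining ones. We use the following consequence of Lusin's theorem.
If measure-preserving maps $\Theta_l$ of $X$ converge pointwise to a
measure-preserving map $\Theta$, then $g^{<N}\circ\Theta_l\to
g^{<N}\circ\Theta$ in measure.

The maps $s_i^\xi$ converge to the identity as $|\xi|\to\infty$. So
$a_k(g^{<N})\to0$ for each fixed $N$. Theorem~\ref{thm:poincare} gives
\[
 a_k(g)\le a_k(g^{<N})+A\,a_0(g^{\ge N}).
\]
By the hypothesis and bounded convergence, $a_0(g^{\ge N})\to0$ as
$N\to\infty$. Therefore $a_k(g)\to0$.

Choose nodes $\xi_0,\xi_1,\dots$ of increasing depth with
$\E_x\,\delta(g(xs_1^{\xi_l}),g(x))\le2^{-l-2}$. The map $s_1^\xi$ changes only
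the label at $\xi$, by a permutation without fixed points. For $P\subseteq\N$,
let $x^P$ be obtained from $x$ by applying $s_1^{\xi_l}$ for all $l\in P$.
Then $x\mapsto x^P$ preserves $\mu$, and $P\mapsto x^P$ is injective for each
$x$. For finite $P$ the triangle inequality gives
\begin{equation}\label{eq:half}
 \E_x\,\delta(g(x^P),g(x))\le\tfrac12 .
\end{equation}
For arbitrary $P$, approximation by finite sets gives the same bound for each
$g^{<N}$, and monotone convergence then gives \eqref{eq:half}.

Choose $P$ by independent fair coin tosses. By \eqref{eq:half}, the event that
$\delta(g(x^P),g(x))<1$ and $x^P\in X'$ has probability at least $1/2$. By
Fubini's theorem, for some fixed $x$ it holds for a set of $P$ of positive
measure. This gives uncountably many points $x^P\in X'$ with
$g(x^P)\in g(x)+\ell_p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:family}(b)]
Suppose $g$ reduces $E|X'$ to $\ell_p$, where $X'$ is conull. Extend $g$ by
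zero. For almost every $x$, the points $x$ and $xs_i$ lie in $X'$ and are
$E$-equivalent. So Theorem~\ref{thm:homomorphism} applies, and it produces an
uncountable $E$-class. This is a contradiction.
\end{proof}

\section{Coarse embeddings and contracting groups}\label{sec:other}
\subsection{Subsets of bounded geometry}
A metric space has \emph{bounded geometry} if, for each $t$, its balls of
radius $t$ have uniformly bounded cardinality. A map $\psi$ is a \emph{coarse
embedding} if $\|\psi(u)-\psi(v)\|$ lies between two nondecreasing unbounded
real functions of the distance from $u$ to $v$.

\begin{proof}[Proof of Theorem~\ref{main:other}(a)]
Take the parameters for $(p,\infty)$ in Table~\ref{tab}. For $D\ge1$ define
\[
 F_D:X\to\ell_q,\qquad
 F_D(x)=\bigl(2^{|\xi|}\kappa(\phi_\xi(x))\bigr)_{|\xi|<D}.
\]
Its image is finite. By Lemma~\ref{lem:geometry}(a) and \eqref{eq:tent},
\[
 \|F_D(xs_i)-F_D(x)\|_q^q\le
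 100^q\sum_k2^{kq}\prod_{l<k}n_lK_l^{-q}=:C^q<\infty .
\]
If $x$ and $y$ first differ at depth $k<D$, then Lemma~\ref{lem:geometry}(b)
and \eqref{eq:tent} give
\begin{equation}\label{eq:far}
 \|F_D(x)-F_D(y)\|_q\ge2^{k-3}.
\end{equation}
So if $2^{k-3}>2t$, the points of $F_D(X)$ in a ball of radius $t$ are
determined by the labels of depth less than $k$. Their number is bounded
independently of $D$. Translate each $F_D(X)$ so that it is at distance at
least $D$ from all the others. The union has bounded geometry.

Suppose that $\psi$ coarsely embeds this union into $\ell_p$. After rescaling,
it sends pairs at distance at most $C$ to pairs at distance at most $1/(10A)$,
with $A$ from Theorem~\ref{thm:poincare}. Let $g_D$ be the translated $F_D$
followed by $\psi$. Then $a_{D-1}(g_D)\le A\,a_0(g_D)\le1/2$. On the other
hand, \eqref{eq:far} applies to $x$ and $xs_1^\xi$ with $k=|\xi|=D-1$. For
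large $D$ their images under $g_D$ are at distance at least $1$, so
$a_{D-1}(g_D)\ge1$. This is a contradiction.
\end{proof}

\subsection{A nonamenable contracting group}
Let a group act faithfully by automorphisms on the rooted tree of words over
a finite alphabet. The \emph{section} $\gamma|_v$ is defined by
$(vw)\gamma=(v\gamma)(w\,\gamma|_v)$. The group is \emph{self-similar} if it
contains all sections of its elements. It is \emph{contracting} if, in
addition, one finite set contains all sufficiently deep sections of each
element \cite{Nek05}.

\begin{proof}[Proof of Theorem~\ref{main:other}(b)]
Take $K_k=2$ and $n_k=n$ for all $k$, with $n\ge4\Lambda_2$ even. Then
$X=L\times X^n$, where $L=L_0$, and the action has the form
\[
 (l,(x_j)_j)\,\gamma=(l\gamma,(x_j\,\gamma|_{l,j})_j).
\]
The element $\gamma|_{l,j}\in\Gamma$ is obtained as follows. Apply $\pi_j$ to
the path in $\overline L$ that starts at $l$ and spells $\gamma$. Join each
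end of the resulting path in $R$ to $*$ along the initial segment of its
petal. This loop spells $\gamma|_{l,j}$. By (P1), the length of
$\gamma|_{l,j}$ is at most $|\gamma|/2+2$.

The rule $((l,j)w)\gamma=(l\gamma,j)(w\,\gamma|_{l,j})$ defines an action of
$\Gamma$ on the words over $L\times\{1,\dots,n\}$. Let $\Gamma'$ be the
quotient of $\Gamma$ by the kernel of this action. It is self-similar. It is
contracting because all sufficiently deep sections of each element have
length at most $4$.

A branch of nodes, together with the labels of a point $x$ along it, forms a
word over this alphabet, and the two actions change these labels in the same
way. So the action on $X$ factors through $\Gamma'$. If $\Gamma'$ were
amenable, its orbit relation would be hyperfinite on a conull Borel set, and
would reduce there to $\ell_2$ by Section~\ref{sec:facts}. Since orbits are
countable, this contradicts Theorem~\ref{thm:homomorphism} with $p=2$.
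\end{proof}

\end{document}
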